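\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{TheoremI}{Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\ZC}{\mathcal{Z}}
\title{The local limit theorem for hyperbolic buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2014, Gou\"ezel proved a local limit theorem with exponent $3/2$ for symmetric random walks on hyperbolic groups. For isotropic random walks on buildings, local limit theorems are known in affine type, and Gilch, M\"uller and Parkinson obtained a central limit theorem in Fuchsian type. We prove the local limit theorem for symmetric isotropic walks on every regular building of irreducible non-elementary hyperbolic type. We show that the Green function has a square root branch point. This gives a complete asymptotic expansion and absolutely continuous spectrum near the spectral radius, also for hyperbolic Coxeter groups and for the simple random walk on surface groups.
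\end{abstract}

\section{Introduction}

\subsection{The case of groups}

Consider an irreducible symmetric random walk of finite range on a finitely generated group. Let $p_n(x,y)$ be its transition probabilities and $\rho=\limsup p_n(x,x)^{1/n}$ be its spectral radius. A \textbf{local limit theorem} describes $p_n(x,y)$ when $n$ tends to infinity. It reflects the behaviour of the \textbf{Green function}
\[G_r(x,y)=\sum_{n\geq 0}p_n(x,y)r^n\]
at its radius of convergence $R=1/\rho$.

On a free group, Lalley \cite{La1} showed that $G_r$ is algebraic, with a square root branch point at $R$. No algebraic equation is known for surface groups. Gou\"ezel and Lalley \cite{GL} nevertheless found the first order asymptotics for cocompact Fuchsian groups, and Gou\"ezel \cite{Go} then obtained the following result.

\begin{TheoremI}\label{thmGouezel}
If the group is non-elementary hyperbolic and the walk is aperiodic, then $p_n(x,y)\sim C(x,y)\rho^n n^{-3/2}$, with $C(x,y)>0$.
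\end{TheoremI}

These proofs control $G_r$ for real $r\leq R$ and end with a Tauberian argument. They give neither an error term nor a continuation of $G_r$ around $R$.

\subsection{The case of buildings}

Let $\Delta$ be the set of chambers of a regular locally finite building of type $(W,S)$, with Weyl distance $\delta$. A random walk on $\Delta$ is \textbf{isotropic} if $p_1(x,y)$ depends only on $\delta(x,y)$. Its transition operator $P$ then belongs to the Hecke algebra of $\Delta$. The simple random walk is an example. So are the walks defined by $B$-bi-invariant measures on a Kac-Moody group over a finite field.

In affine type, the representation theory of the Hecke algebra leads to local limit theorems, see \cite{Pa2,PS}. This tool is not available for the other infinite types, see \cite[3.4]{Pa3}. For Fuchsian buildings, Gilch, M\"uller and Parkinson \cite{GMP} proved a law of large numbers and a central limit theorem by a renewal argument. To our knowledge, the local limit theorem has remained open for these buildings, except when the walk can be identified with a walk on a group and Theorem~\ref{thmGouezel} applies. We prove it in all hyperbolic types, with no assumption on automorphisms (see Theorem~\ref{thmBranch} and subsection~\ref{subEnd}).

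\begin{TheoremI}\label{thmMain}
Assume that $(W,S)$ is irreducible and that $W$ is Gromov hyperbolic and not virtually cyclic. Consider an irreducible symmetric isotropic random walk of finite range on $\Delta$. Let $x,y\in\Delta$.
\begin{enumerate}
\item There exist functions $\mathsf a,\mathsf b$, holomorphic near $R$, such that $\mathsf b(R)>0$ and
\[G_r(x,y)=\mathsf a(r)-\mathsf b(r)\sqrt{R-r}\]
for $r\leq R$ close to $R$.
\item There exist $c_0>0$ and real numbers $c_1,c_2,\ldots$ such that for every $N\geq 1$,
\[p_n(x,y)=\rho^n n^{-3/2}\Big(c_0+\frac{c_1}{n}+\cdots+\frac{c_{N-1}}{n^{N-1}}+O(n^{-N})\Big)\]
when $n\to\infty$ through the integers for which $p_n(x,y)>0$.
\item For some $\varepsilon>0$, the spectrum of $P$ on $\ell^2(\Delta)$ contains $[\rho-\varepsilon,\rho]$ and is purely absolutely continuous on this interval.
\end{enumerate}
\end{TheoremI}

We allow thin buildings. Theorem~\ref{thmMain} thus sharpens Theorem~\ref{thmGouezel} for hyperbolic Coxeter groups, and for the simple random walk on surface groups (see Corollary~\ref{corSurface}). We also deduce that $\rho$ depends analytically on the walk (see Corollary~\ref{corAnalytic}).

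\paragraph{Basic ideas of the proof}
We replace the algebraic system of \cite{La1} by one equation in a Banach space. Restricting to radial functions turns $P$ into a matrix indexed by $W$. We find a half-space $A$ of $W$ which is the disjoint union of translates of itself and of a small set $Q$. Let $\Gamma_r$ be the Green function of the walk killed outside $A$, restricted to the boundary of $A$. Cutting paths into excursions gives an equation $\Gamma_r=\Phi(r,\Gamma_r)$.

The main point is that the singularity of the Green function is not seen on $Q$. We introduce a class of \emph{negligible} subsets of $W$, which contains $Q$ and the walls. We prove that $G_R$ defines a bounded operator on each of them, with exponentially small tails (see Proposition~\ref{propMain}). It follows that $\Phi$ is holomorphic near $(R,\Gamma_R)$ and that its differential in the second variable is compact. By positivity, the leading eigenvalue of this differential is simple, and the branch point follows.

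Several ideas come from earlier work. The bound on spheres and the use of random barriers are due to Gou\"ezel \cite{Go}. The summability on negligible sets is a growth gap argument in the manner of \cite{DOP}, and the boundedness on $Q$ is an analogue of the spectral non-degeneracy of \cite{DG}. Disjoint families of walls are used as in \cite{DJ}. The last step is an infinite dimensional form of the Drmota-Lalley-Woods theorem \cite[VII.6]{FS}, as in \cite{La2}.

\paragraph{Frameworks}
The hypothesis on $W$ holds for all Fuchsian buildings and for all irreducible types of rank $3$ which are neither spherical nor affine. We do not treat non-symmetric walks or non-hyperbolic types. The exponent is not $3/2$ in affine types of higher rank, see \cite{Pa2}. The constants $\rho$ and $c_j$ are not explicit.

\paragraph{Organization of the paper}
Section~\ref{secPrelim} fixes the notation and introduces negligible sets. Section~\ref{secGreen} contains the estimates on the Green function. The functional equation is set up in section~\ref{secEquation}, and Theorem~\ref{thmMain} is proved in section~\ref{secLLT}.

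\section{Buildings and negligible sets}\label{secPrelim}

Throughout, $S$ is finite and $(W,S)$ satisfies the hypothesis of Theorem~\ref{thmMain}. We refer to \cite{AB} for Coxeter groups and buildings and to \cite{GH} for hyperbolic spaces.

\subsection{Walls and half-spaces}

We equip $W$ with the distance $d(a,b)=\ell(a^{-1}b)$ of its Cayley graph, and we set $W_{\leq k}=\{w\mid \ell(w)\leq k\}$. The \textbf{wall} $H_t$ of a reflection $t$ is the set of edges of the form $\{a,ta\}$. Its \textbf{carrier} $\NC(H_t)$ is the set of their endpoints. The wall cuts $W$ into two \textbf{half-spaces} $A$ and $A^c=tA$. A geodesic crosses each wall at most once, so half-spaces are convex.

Let $\overline W=W\cup\partial W$ be the Gromov compactification. An \textbf{open set at infinity} is an open subset of $\overline W$ which meets $\partial W$. We use two standard properties of non-elementary hyperbolic groups (see \cite[8.2]{Gr} and \cite{KS}).
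\begin{itemize}
\item Elements of infinite order act on $\overline W$ with north-south dynamics, and their pairs of fixed points are dense in $\partial W\times\partial W$.
\item The limit set of a quasi-convex subgroup of infinite index is nowhere dense in $\partial W$.
\end{itemize}

\begin{Lemma}\label{lemWall}
The centralizer $Z(t)$ of a reflection $t$ is quasi-convex, has infinite index, and has finitely many orbits on $\NC(H_t)$.
\end{Lemma}

\begin{proof}
The orbit of $a\in\NC(H_t)$ is determined by $a^{-1}ta\in S$. Let $\gamma$ be a geodesic with endpoints in $\NC(H_t)$. Then $\gamma$ and $t\gamma$ have adjacent endpoints, so $d(c,tc)$ is uniformly bounded for $c\in\gamma$. A path from $c$ to $tc$ crosses $H_t$. Hence $\NC(H_t)$ and $Z(t)$ are quasi-convex.

Suppose that $Z(t)$ has finite index. Then the root of $t$ has a finite orbit. In the geometric representation of an irreducible Coxeter group, every proper invariant subspace lies in the radical of the bilinear form \cite[V.4.7]{Bo}. The orbit therefore spans this faithful representation and $W$ is finite, a contradiction.
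\end{proof}

\begin{Lemma}\label{lemNesting}
Let $A$ be a half-space.
\begin{enumerate}
\item There is an open set at infinity $V$ such that $V\cap W\subset A$.
\item Let $U$ be an open set at infinity. Every coset of a normal subgroup of finite index contains an element $y$ such that $yA\subset U$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $H_t$ be the wall of $A$. By Lemma~\ref{lemWall}, some $\xi\in\partial W$ is not a limit of points of $\NC(H_t)$. A small neighbourhood $V$ of $\xi$ then lies on one side of $H_t$. Otherwise geodesics between points close to $\xi$ would meet $\NC(H_t)$ close to $\xi$. One of $V$ and $tV$ is suitable.

(2) Let $\Lambda y_0$ be the coset. Apply (1) to $y_0A^c$ to get $V$. Choose $\gamma$ with repelling point in $V$ and attracting point in $U$. Then $\gamma^ny_0A\subset U$ for large $n$, and we can take $\gamma^n\in\Lambda$.
\end{proof}

We write $A\Subset A'$ when the closures of $A$ and of $A'^c$ in $\overline W$ are disjoint. In this case there exists $K$ such that
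\begin{equation}\label{eqSeparated}
d(a,b)\geq \ell(a)+\ell(b)-K\qquad\text{for all }a\in A,\ b\notin A'.
\end{equation}
By Lemma~\ref{lemNesting}, given two half-spaces $A$ and $A'$, we have $yA\Subset A'$ for some $y$ in any prescribed coset of a normal subgroup of finite index.

\subsection{Negligible sets}

\begin{Definition}
A set $\LC\subset W$ is \textbf{negligible} if there exist half-spaces $A,B$ such that $\LC\cap B^{-1}A=\emptyset$.
\end{Definition}

The set $B^{-1}A$ does not change if we translate $A$ and $B$ by the same element. Shrinking $A$ and $B$, we can always assume that $A\Subset B^c$. We call $u$ a \textbf{factor} of $w$ if $w=w_1uw_2$ with $\ell(w)=\ell(w_1)+\ell(u)+\ell(w_2)$.

\begin{Lemma}\label{lemNegligible}
\begin{enumerate}
\item If $\LC$ is negligible and $A$ is any half-space, then $\LC\cap B^{-1}A=\emptyset$ for some half-space $B$.
\item Finite sets are negligible. Inverses, products and finite unions of negligible sets are negligible. The set of factors of the elements of a negligible set is negligible.
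\item Quasi-convex subgroups of infinite index are negligible. So is
\[\ZC=\{a^{-1}b\mid a,b\in\NC(H)\text{ for some wall }H\}.\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $\LC\cap B_0^{-1}A_0=\emptyset$. Choose $y$ with $yA\subset A_0$ and set $B=y^{-1}B_0$.

(2) For a finite set, take $A$ and $B$ far apart. The case of inverses is clear. Let $\LC_1$ and $\LC_2$ be negligible, with $B_1\LC_1\subset A_1^c$. By (1), applied to $\LC_2^{-1}$, there is a half-space $A_2$ disjoint from $A_1^c\LC_2$. Thus $B_1\LC_1\LC_2\cap A_2=\emptyset$ and $\LC_1\LC_2$ is negligible. If $A\cap B=\emptyset$, then $e\notin B^{-1}A$. We can therefore add $e$ to a negligible set, and unions are contained in products.

Finally, let $A\cap B=\emptyset$, let $w=w_1uw_2$ be as above, and assume that $b\in B$ and $bu\in A$. A geodesic through $bw_1^{-1}$, $b$, $bu$, $buw_2$ crosses the walls of $B$ and $A$ between $b$ and $bu$, and nowhere else. Hence $bw_1^{-1}\in B$ and $buw_2\in A$, so $w\in B^{-1}A$.

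(3) Let $Z$ be such a subgroup. Take open sets at infinity $U,V$ with disjoint closures. A coset $aZ$ which meets $U$ and $V$ meets a fixed ball, by quasi-convexity. There are thus finitely many such cosets. Their limit sets are nowhere dense, so we can shrink $U$ until no coset meets both $U$ and $V$. For half-spaces $B\subset U$ and $A\subset V$ we get $Z\cap B^{-1}A=\emptyset$. The last assertion follows from Lemma~\ref{lemWall} and (2), because $\ZC=\bigcup_{s\in S}\NC(H_s)$.
\end{proof}

\subsection{Buildings}

Each $s$-panel of $\Delta$ contains $q_s+1$ chambers, where $q_s\geq 1$. The gallery distance is $d(x,y)=\ell(\delta(x,y))$. For each $x$, the map $\delta(x,\cdot):\Delta\to W$ is $1$-Lipschitz. In an apartment identified with $W$, we have $\delta(a,b)=a^{-1}b$. If $\ell(uv)=\ell(u)+\ell(v)$, then $\delta(x,z)=uv$ if and only if some $y$ satisfies $\delta(x,y)=u$ and $\delta(y,z)=v$.

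The number $q_w=q_{w^{-1}}$ of chambers $y$ such that $\delta(x,y)=w$ is the product of the $q_s$ along a reduced word for $w$, and $q_s$ depends only on the conjugacy class of $s$ (see \cite{Pa1}). Therefore
\begin{equation}\label{eqq}
q_{uv}\geq q_uq_v\,(\max_s q_s)^{\ell(uv)-\ell(u)-\ell(v)}.
\end{equation}

Since $W$ is hyperbolic, so is $\Delta$ (see \cite[12.6 and 18.3]{Da}). Set $(a|b)_y=\frac12(d(a,y)+d(y,b)-d(a,b))$ and fix $\kappa>0$ such that
\begin{equation}\label{eqHyp}
(a|c)_y\geq\min\big((a|b)_y,(b|c)_y\big)-\kappa\qquad\text{for all }a,b,c,y\in\Delta.
\end{equation}
The three internal points of a geodesic triangle are at uniformly bounded distance from each other. In particular, if $(a|b)_y\leq K$, then $y$ is within a constant $C_K$ of the point of any geodesic from $a$ to $b$ which lies at distance $\min(d(a,y),d(a,b))$ from $a$.

\begin{Lemma}\label{lemTriangle}
If $\LC_1$ and $\LC_2$ are negligible, then so is the set of all $\delta(x,z)$ such that $\delta(x,y)\in\LC_1$ and $\delta(y,z)\in\LC_2$ for some $y$.
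\end{Lemma}

\begin{proof}
Let $c\in[x,z]$, $c_1\in[x,y]$ and $c_2\in[y,z]$ be chambers next to the internal points of a geodesic triangle. Then
\[\delta(x,z)=\delta(x,c)\delta(c,z)\in\delta(x,c_1)\,W_{\leq C}\,\delta(c_2,z)\]
for a uniform $C$. Moreover $\delta(x,c_1)$ and $\delta(c_2,z)$ are factors of $\delta(x,y)$ and $\delta(y,z)$. We conclude with Lemma~\ref{lemNegligible}(2).
\end{proof}

\begin{Lemma}\label{lemCount}
For every $K$ there exists $C$ such that for all $y\in\Delta$, $w\in W$ and $k\geq 0$, at most $Cq_w$ pairs $(a,b)$ satisfy $\delta(a,b)=w$, $d(a,y)=k$ and $(a|b)_y\leq K$.
\end{Lemma}

\begin{proof}
Fix a factorization $w=uv$ with $\ell(w)=\ell(u)+\ell(v)$ and $\ell(u)=\min(k,\ell(w))$. For such a pair, the chamber $c$ with $\delta(a,c)=u$ and $\delta(c,b)=v$ is within $C_K$ of $y$. Each $c$ arises from at most $q_uq_v=q_w$ pairs.
\end{proof}

\subsection{Isotropic random walks}\label{subWalks}

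Let $T_w$ be the operator on $\ell^2(\Delta)$ with kernel $\mathbf 1_{\{\delta(x,y)=w\}}$. It is the product of the $T_s$ along a reduced word, and the $T_w$ span an algebra \cite{Pa1}. We consider
\[P=\sum_{w\in W}\mu(w)q_w^{-1}T_w,\]
where $\mu$ is a probability measure on $W$ with $\mu(w)=\mu(w^{-1})$, supported in $W_{\leq m}$ for some $m\geq 1$. Then $P$ is self-adjoint and $\rho=\|P\|$ is the maximum of its spectrum \cite{Wo}.

\emph{Until subsection~\ref{subEnd}, we assume that $\mu(s)>0$ for all $s\in S$.}

The number $G_r(x,y)$ depends only on $w=\delta(x,y)$, and we denote it by $G_r(w)$. Fix $o\in\Delta$ and set
\[g_r(w)=q_w^{1/2}G_r(w),\qquad f_r(w)=\frac{g_r(w)}{g_r(e)},\qquad \eta(r)=\sum_{w\in W}g_r(w)^2=\sum_{x\in\Delta}G_r(o,x)^2.\]
We have $\eta(r)<\infty$ for $r<R$. Adding one step to a path gives the Harnack inequality
\begin{equation}\label{eqHarnack}
g_r(w)\leq C^{\ell(u)+\ell(v)}g_r(uwv)\qquad(1/2\leq r\leq R).
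\end{equation}
The series $F_r(x,y)=G_r(x,y)/G_r(e)$ counts the paths from $x$ which reach $y$ for the first time at their last step. Thus $G_r(x,z)\geq F_r(x,y)G_r(y,z)$. Applying this in an apartment and using \eqref{eqq}, we get
\begin{equation}\label{eqSuper}
g_r(uv)\geq c_Kf_r(u)g_r(v)\qquad\text{if }\ell(uv)\geq\ell(u)+\ell(v)-K,
\end{equation}
where $c_K>0$ does not depend on $r<R$.

\section{The Green function on negligible sets}\label{secGreen}

The goal of this section is the following estimate.

\begin{Proposition}\label{propMain}
The kernel $G_R$ is finite. For every negligible set $\LC$, there exist $C,c>0$ such that for all $k$,
\[\Big\|\sum_{w\in\LC,\ \ell(w)=k}G_R(w)T_w\Big\|\leq Ce^{-ck}.\]
\end{Proposition}

We show in subsection~\ref{subSummable} that $g_R^2$ is summable on $\LC$. In subsection~\ref{subDecay} we improve this to an exponential decay, and in subsection~\ref{subNorm} we pass to operator norms.

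\subsection{Square summability}\label{subSummable}

\begin{Lemma}\label{lemPacking}
Let $A$ be a half-space and $k_0\geq 0$. There exists $C$ with the following property. Let $Y\subset W$, and assume that for each $w\in Y$ there is $y_w\in wW_{\leq k_0}$ such that $y_wA$ is disjoint from $Y\cup\{e\}$. Then $\sum_{w\in Y}f_r(w)^2\leq C$ for $1/2\leq r<R$.
\end{Lemma}

\begin{proof}
Choose a half-space $A_1\Subset A$, with constant $K$ in \eqref{eqSeparated}. For $v\in Y\cup\{e\}$ and $x\in y_wA_1$, we have
\begin{equation}\label{eqPacking}
d(v,x)\geq d(v,y_w)+d(y_w,x)-K\geq d(v,w)+d(w,x)-K-2k_0.
\end{equation}
If $x\in y_vA_1\cap y_wA_1$, we add this inequality to the symmetric one and obtain $d(v,w)\leq K+2k_0$. Each $x$ thus lies in at most $N=|W_{\leq K+2k_0}|$ of the sets $y_wA_1$.

By \eqref{eqPacking} for $v=e$, together with \eqref{eqSuper} and \eqref{eqHarnack}, we have $g_r(y_wa)\geq c\,f_r(w)g_r(a)$ for $a\in A_1$. Hence
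\[N\eta(r)\geq c^2\sum_{w\in Y}f_r(w)^2\sum_{a\in A_1}g_r(a)^2.\]
As $W=A_1\cup tA_1$ for a reflection $t$, the last sum is at least $c'\eta(r)$ by \eqref{eqHarnack}. It remains to divide by $\eta(r)$.
\end{proof}

\begin{Lemma}\label{lemSummable}
The kernel $G_R$ is finite, the sums $\sum_{\ell(w)=k}g_R(w)^2$ are bounded independently of $k$, and $\sum_{w\in\LC}g_R(w)^2<\infty$ for every negligible set $\LC$.
\end{Lemma}

\begin{proof}
We first bound the same sums for $f_r$, uniformly in $r<R$. Let $A,B$ be half-spaces with $A\Subset B^c$, and let $t$ be the reflection in the wall of $B$. For $w\in W$, choose $y_w\in\{w,wt\}$ such that $y_w^{-1}\in B$. Then $y_wA\subset B^{-1}A$, so Lemma~\ref{lemPacking} applies to $Y=W\setminus B^{-1}A$. This treats negligible sets.

By \eqref{eqSeparated}, $\ell(y_wa)\geq\ell(w)-\ell(t)+\ell(a)-K$ for $a\in A$. After shrinking $A$, this is greater than $\ell(w)$. Lemma~\ref{lemPacking} then applies to all spheres, with the same constant.

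It remains to bound $G_r(e)$. For $x\neq y$, let $G^y_r$ count the loops at $x$ which avoid $y$. Then $G_r(e)=G_r^y+F_r(x,y)^2G_r(e)$, and in particular $F_r(x,y)\leq 1$. Appending a fixed minimal gallery to such a loop gives $F_r(x,y)\geq c(x,y)G^y_r$. Thus $(1-F_r(x,y)^2)G_r(e)$ is bounded. If $G_r(e)$ were unbounded, then $f_r(w)$ would tend to $q_w^{1/2}\geq 1$ for every $w$. This is impossible, because infinite cyclic subgroups are negligible.
\end{proof}

\subsection{Exponential decay}\label{subDecay}

In this subsection we write $G=G_R$. Fix $\epsilon>0$ such that $e^{2\epsilon\kappa}\leq 2$, and set $K=m+\epsilon^{-1}\log 8$ and $K_1=2K+4\kappa$. For $y,y'\in\Delta$, let
\[\Psi(y,y')=\sum_{a,b}e^{-\epsilon d(a,y)-\epsilon d(y',b)}G(a,b)^2,\]
where the sum runs over the pairs of chambers such that
\begin{equation}\label{eqAligned}
d(a,b)\geq d(a,y)+d(y,y')+d(y',b)-K_1.
\end{equation}

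\begin{Lemma}\label{lemBarriers}
There exists $C_0$ with the following property. Let $L>K+2\kappa$ and let $o=y_0,y_1,\ldots,y_{n+1}=x$ be successive chambers on a geodesic, with $d(y_i,y_{i+1})=L$. Then
\[G(o,x)^2\leq\prod_{i=0}^nC_0\Psi(y_i,y_{i+1}).\]
\end{Lemma}

\begin{proof}
Let $1\leq i\leq n$ and set $D_i(a,b)=e^{-\epsilon(a|b)_{y_i}}$. Let $h_i(a)$ be the infimum of the sums $\sum_{j<k}D_i(a_j,a_{j+1})$ over all chains $a=a_0,\ldots,a_k=x$ with $k\geq 1$. By \eqref{eqHyp} and the chain argument which constructs visual metrics \cite[Chapter 7]{GH}, we have
\[\tfrac12D_i(a,x)\leq h_i(a)\leq D_i(a,x),\qquad |h_i(a)-h_i(a')|\leq D_i(a,a').\]
Let $\theta_1,\ldots,\theta_n$ be independent and uniform in $[1/8,1/4]$. Set
\[U_i=\{a\mid h_i(a)\leq\theta_i\},\qquad \BC_i=\{a\in U_i\mid d(a,\Delta\setminus U_i)\leq m\},\]
and let $\BC_0=\{o\}$ and $\BC_{n+1}=\{x\}$. We have $o\notin U_i$ and $x\in U_i$. If $d(a,a')\leq m$, then $D_i(a,a')\leq e^{\epsilon m}e^{-\epsilon d(a,y_i)}$. Therefore
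\begin{equation}\label{eqProba}
\mathbb P(a\in\BC_i)\leq 8e^{\epsilon m}e^{-\epsilon d(a,y_i)},
\end{equation}
and this also holds for $i=0$ and $i=n+1$.

If $b\in U_i$, then $(b|x)_{y_i}\geq\epsilon^{-1}\log 2\geq2\kappa$. As $(o|x)_{y_i}=0$, we deduce from \eqref{eqHyp} that
\begin{equation}\label{eqBack}
(b|y_{i-1})_{y_i}\leq(b|o)_{y_i}\leq\kappa.
\end{equation}
If $a\in\BC_i$, then $D_i(a',x)>1/8$ for some $a'$ within $m$ of $a$. Hence
\begin{equation}\label{eqForward}
(a|y_{i+1})_{y_i}\leq(a|x)_{y_i}\leq K,\qquad\text{and so}\qquad(a|y_i)_{y_{i+1}}\geq L-K>2\kappa.
\end{equation}
Note that \eqref{eqBack} holds for $b\in\BC_{n+1}$ and \eqref{eqForward} holds for $a\in\BC_0$.

These inequalities have two consequences. First, $\BC_i\cap U_{i+1}=\emptyset$ for $i<n$. Second, if $a\in\BC_i$ and $b\in\BC_{i+1}$, then $(a|b)_{y_{i+1}}\leq2\kappa$ by \eqref{eqHyp}, so \eqref{eqAligned} holds for $(y,y')=(y_i,y_{i+1})$.

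By the first consequence, a path of the walk from $o$ to $x$ visits $\BC_1,\ldots,\BC_n$ in this order, at its successive entrances in $U_1,\ldots,U_n$. Thus
\[G(o,x)\leq\sum_{a_1\in\BC_1,\ldots,a_n\in\BC_n}G(o,a_1)G(a_1,a_2)\cdots G(a_n,x).\]
Bounding this product of matrices by Hilbert-Schmidt norms, we get
\[G(o,x)^2\leq\prod_{i=0}^n\Sigma_i,\qquad\text{where }\Sigma_i=\sum_{a\in\BC_i,\,b\in\BC_{i+1}}G(a,b)^2.\]
Take the $(n+1)$-th root and then the expectation. H\"older's inequality gives $G(o,x)^2\leq\prod_i\mathbb E\,\Sigma_i$. By independence, \eqref{eqProba} and the second consequence, $\mathbb E\,\Sigma_i\leq 64e^{2\epsilon m}\Psi(y_i,y_{i+1})$.
\end{proof}

\begin{Lemma}\label{lemDecay}
If $\LC$ is negligible, then $\sum_{w\in\LC,\,\ell(w)=k}g_R(w)^2$ decays exponentially with $k$.
\end{Lemma}

\begin{proof}
We may assume that $\LC$ contains the factors of its elements. Set
\[\sigma_L=\sup_{y\in\Delta}\ \sum_{y'}\Psi(y,y'),\]
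where $y'$ runs over the chambers such that $\delta(y,y')\in\LC$ and $d(y,y')=L$. We claim that $\sigma_L\to0$ when $L\to\infty$.

Fix $y$ and consider the triples $(a,y',b)$ in this sum for which $d(a,y)=k$ and $d(y',b)=l$. By \eqref{eqAligned}, both $(a|b)_y$ and $(a|b)_{y'}$ are at most $K_1/2$. The pair $(a,b)$ therefore leaves a bounded number of choices for $y'$. Moreover $w=\delta(a,b)$ lies in $W_{\leq k}\LC W_{\leq l}$ and satisfies $|\ell(w)-k-l-L|\leq K_1$. By Lemma~\ref{lemCount},
\[\sigma_L\leq C\sum_{k,l\geq0}e^{-\epsilon(k+l)}\sum_{\substack{w\in W_{\leq k}\LC W_{\leq l}\\ |\ell(w)-k-l-L|\leq K_1}}g_R(w)^2.\]
By Lemma~\ref{lemSummable}, the inner sum is bounded independently of $k,l,L$. For fixed $k$ and $l$ it tends to $0$ when $L\to\infty$, since $W_{\leq k}\LC W_{\leq l}$ is negligible. The claim follows by dominated convergence.

Choose $L>K+2\kappa$ with $C_0\sigma_L\leq1/2$. Summing Lemma~\ref{lemBarriers} over $x$, we get
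\[\sum_{w\in\LC,\ \ell(w)=(n+1)L}g_R(w)^2\leq(C_0\sigma_L)^{n+1}\leq2^{-n-1}.\]
The other lengths reduce to these by \eqref{eqHarnack}.
\end{proof}

\subsection{Operator norms}\label{subNorm}

The next lemma is Haagerup's inequality, with the proof used for hyperbolic groups in \cite{Ha}. Together with Lemmas~\ref{lemSummable} and~\ref{lemDecay}, it proves Proposition~\ref{propMain}.

\begin{Lemma}
There exists $C$ such that for every $k$ and every function $\varphi\geq0$ on $W$,
\[\Big\|\sum_{\ell(w)=k}\varphi(w)T_w\Big\|\leq C(k+1)\Big(\sum_{\ell(w)=k}q_w\varphi(w)^2\Big)^{1/2}.\]
\end{Lemma}

\begin{proof}
For each $x$, choose a geodesic from $x$ to $o$ and let $c_j(x)$ be its point at distance $j$ from $x$. If $d(x,x')=k$, set $j=\lceil(o|x')_x\rceil$ and $j'=\lceil(o|x)_{x'}\rceil$. Then $j+j'\in\{k,k+1\}$, and we split the kernel into at most $2(k+1)$ parts according to $(j,j')$.

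In one part, group the rows according to $c=c_j(x)$ and the columns according to $c'=c_{j'}(x')$. If the entry $(x,x')$ is nonzero, then $c$ and $c'$ are next to internal points of a triangle with vertices $o,x,x'$. So $d(c,c')$ and $(x|x')_c$ are uniformly bounded. Each row and each column of blocks thus contains a bounded number of nonzero blocks. By Lemma~\ref{lemCount}, the squared Hilbert-Schmidt norm of a block is at most $C\sum_w q_w\varphi(w)^2$. The lemma follows.
\end{proof}

\section{A functional equation}\label{secEquation}

\subsection{Radial functions}

For $a\in W$, let $\mathbf e_a$ be $q_a^{-1/2}$ times the indicator function of $\{x\mid\delta(o,x)=a\}$. These vectors are orthonormal, and
\begin{equation}\label{eqHecke}
T_s\mathbf e_a=q_s^{1/2}\mathbf e_{as}+(q_s-1)\mathbf 1_{\{\ell(as)<\ell(a)\}}\mathbf e_a.
\end{equation}
Set $\bar P(a,b)=\langle P\mathbf e_a,\mathbf e_b\rangle$. This symmetric nonnegative matrix has norm at most $\rho$. Its entries vanish if $d(a,b)>m$ and are positive if $d(a,b)=1$. Set $\bar G_r=\sum_nr^n\bar P^n$. Then $\bar G_r(e,w)=g_r(w)$.

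We call a complex matrix $X$ \textbf{regular} if the matrix $|X|$ of the moduli of its entries is a bounded operator on $\ell^2$, and we then denote by $\|X\|$ the norm of this operator. Regular matrices of a given shape form a Banach space, and this norm is submultiplicative. Inequalities between matrices are understood entry by entry.

\begin{Lemma}\label{lemRadial}
Let $Y\subset W$ be negligible. The restriction of $\bar G_R$ to $Y\times Y$ is regular, and it is the limit in norm of the restrictions of $\bar G_r$ when $r\nearrow R$. The norm of its part supported on $\{d(a,b)\geq k\}$ tends to $0$ when $k\to\infty$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lemTriangle}, the Weyl distances between chambers $x,x'$ with $\delta(o,x),\delta(o,x')\in Y$ lie in a negligible set. Moreover $d(x,x')\geq d(\delta(o,x),\delta(o,x'))$. The three assertions now follow from Proposition~\ref{propMain}.
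\end{proof}

\subsection{A self-similar decomposition of a half-space}

By Lemma~\ref{lemNegligible}, we can fix half-spaces $A$ and $B$ such that
\begin{equation}\label{eqChoice}
e\in B,\qquad A\Subset B^c,\qquad B^{-1}A\cap\ZC W_{\leq2m}=\emptyset.
\end{equation}
In particular $d(A,B)>2m$. The matrix $\bar P$ is not invariant under $W$ in general, but we have the following substitute.

\begin{Lemma}\label{lemTranslation}
If $e\in yB$, then $\bar P(ya,yb)=\bar P(a,b)$ for all $a\in A$ and $b\in W$.
\end{Lemma}

\begin{proof}
By \eqref{eqHecke}, it suffices to show that $\ell(cs)<\ell(c)$ if and only if $\ell(ycs)<\ell(yc)$, for $s\in S$ and $d(c,a)\leq m$. Let $H$ be the wall containing the edge $\{c,cs\}$. The two conditions say that $H$ separates $c$ from $e$ and from $y^{-1}$ respectively. Both $e$ and $y^{-1}$ lie in the convex set $B$. If $H$ separated them, then $\NC(H)$ would contain some $b'\in B$, and $b'^{-1}a$ would lie in $\ZC W_{\leq m}$. This contradicts \eqref{eqChoice}.
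\end{proof}

As $W$ is finitely generated and linear, it has a torsion-free normal subgroup $\Lambda$ of finite index such that $\Lambda\cap W_{\leq4m+2}=\{e\}$.

\begin{Lemma}\label{lemLaminar}
Two half-spaces $\lambda A$ and $\lambda'A$, with $\lambda,\lambda'\in\Lambda$, which do not contain $e$ are either nested or at distance greater than $2m$.
\end{Lemma}

\begin{proof}
Let $t$ and $t'$ be the reflections in their walls, so that $tt'\in\Lambda$. If $t=t'$, the half-spaces are equal. Otherwise $tt'$ has infinite order, so one of the four quadrants determined by the two walls is empty. It is not the quadrant of $e$, and thus the half-spaces are nested or disjoint. If they were disjoint and at distance at most $2m$, their carriers would be at distance at most $2m$. Then $tt'$ would be conjugate to an element of $W_{\leq4m+2}$, which is impossible.
\end{proof}

Let $E\subset W$ contain $e$. Consider the half-spaces $\lambda A$ with $\lambda\in\Lambda$ and $E\subset\lambda B$. Each of them lies in a maximal one, since only finitely many walls separate two points. We write the maximal ones, without repetition, as $yA$ for $y\in Y(E)$, where $y\in\Lambda$ and $E\subset yB$. They are at distance greater than $2m$ from each other and from $E$. Set
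\[Q(E)=W\setminus\Big(E\cup\bigcup_{y\in Y(E)}yA\Big).\]
Let $\partial E$ be the set of points of $E$ which have a neighbour outside $E$.

\begin{Lemma}\label{lemRemainder}
If $\partial E$ is negligible, then $Q(E)$ is negligible.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lemNesting}, there exist representatives $x_1,\ldots,x_n$ of $W/\Lambda$ such that
\[x_1B^c\supset x_1A\supset x_2B^c\supset x_2A\supset\cdots\supset x_nA.\]
By Lemma~\ref{lemNegligible}(1), there is a half-space $B_1$ such that $B_1^{-1}x_1B^c$ is disjoint from $\partial E$. We show that $Q(E)$ is disjoint from $B_1^{-1}x_nA$.

Let $w\notin E$ belong to $b^{-1}x_nA$, with $b\in B_1$. Choose $i$ such that $\lambda=b^{-1}x_i\in\Lambda$. Then $w\in\lambda A$. The set $\lambda B^c$ is connected, contains $w$ and does not meet $\partial E$. Hence it does not meet $E$. Thus $E\subset\lambda B$ and $w\notin Q(E)$.
\end{proof}

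\subsection{The equation}\label{subEquation}

We first take $E=A^c$ and write $Y=Y(E)$ and $Q=Q(E)$. Then
\[A=Q\sqcup\bigsqcup_{y\in Y}yA.\]
The set $Y$ is nonempty by Lemma~\ref{lemNesting}. The set $Q$ is negligible, because $\partial E$ lies in the carrier of a wall. Let
\[I=\{a\in A\mid \bar P(a,b)>0\text{ for some }b\notin A\}\subset Q,\]
and let $\EC$ be the Banach space of regular matrices indexed by $I\times I$. For a set $\Omega\subset W$, we denote by $\bar P_\Omega$ the restriction of $\bar P$ to $\Omega\times\Omega$. Set
\[\bar G_r^A=\sum_nr^n\bar P_A^n\qquad\text{and}\qquad\Gamma_r=\bar G_r^A|_{I\times I}.\]
All the entries of $\bar G^A_r$ are positive, since $A$ is connected. The map $r\mapsto\Gamma_r\in\EC$ is holomorphic for $|r|<R$. We have $0\leq\bar G^A_R-\bar G^A_r\leq\bar G_R-\bar G_r$, so Lemma~\ref{lemRadial} shows that $\Gamma_r\to\Gamma_R$ in $\EC$ when $r\nearrow R$.

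Let $J$ be the matrix indexed by $Q\times(Y\times I)$ with entries $J(u,(y,a))=\bar P(u,ya)$. It is regular. By Lemma~\ref{lemTranslation}, the walk enters and leaves $yA$ through $yI$, and every step out of $yA$ lands in $Q$. In particular no column of $J$ is zero. For $z\in\C$ and $X\in\EC$, set
\[M(z,X)=z\bar P_Q+z^2J(1\otimes X)J^{\mathsf T},\qquad\Phi(z,X)=\big(1-M(z,X)\big)^{-1}\big|_{I\times I}.\]

\begin{Proposition}\label{propEquation}
For $0\leq r\leq R$, we have $\|M(r,\Gamma_r)\|<1$ and
\begin{equation}\label{eqFixed}
\Gamma_r=\Phi(r,\Gamma_r).
\end{equation}
In particular $\Phi$ is holomorphic near $(r,\Gamma_r)$.
\end{Proposition}

\begin{proof}
Write $M=M(r,\Gamma_r)$. A path in $A$ with endpoints in $Q$ splits uniquely into steps inside $Q$ and excursions into the sets $yA$. By Lemma~\ref{lemTranslation}, the Green function of $yA$ restricted to $yI$ is $\Gamma_r$. Therefore
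\[\sum_{n\geq0}M^n=\bar G_r^A|_{Q\times Q}.\]
By Lemma~\ref{lemRadial}, the right side has norm at most some $N<\infty$. The matrix $M$ is symmetric and nonnegative. For a unit vector $v\geq0$, Jensen's inequality gives
\[\sum_n\|Mv\|^{2n}\leq\sum_n\langle M^{2n}v,v\rangle\leq N.\]
Hence $\|M\|^2\leq1-1/N$, and the proposition follows.
\end{proof}

We now recover the Green function of the whole space. Fix $w\in W$ and take $E_0=W_{\leq\ell(w)}$. Then $W$ is the disjoint union of the negligible set $Q_0=E_0\cup Q(E_0)$ and of the half-spaces $yA$, for $y\in Y(E_0)\neq\emptyset$. Define $J_0$ and $M_0$ as above, with $Q_0$ and $Y(E_0)$ in place of $Q$ and $Y$. The same proof gives $\|M_0(r,\Gamma_r)\|<1$ and
\begin{equation}\label{eqRoot}
g_r(w)=\Phi_w(r,\Gamma_r),\qquad\text{where }\Phi_w(z,X)=\big(1-M_0(z,X)\big)^{-1}(e,w).
\end{equation}
The function $\Phi_w$ is holomorphic near $(R,\Gamma_R)$. All the entries of $(1-M_0(R,\Gamma_R))^{-1}=\bar G_R|_{Q_0\times Q_0}$ are positive. Consequently
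\begin{equation}\label{eqRootPositive}
\partial_X\Phi_w(R,\Gamma_R)(X)>0\qquad\text{for every nonzero }X\geq0.
\end{equation}

\section{The local limit theorem}\label{secLLT}

\subsection{The branch point}

For $0<r\leq R$, let $\DC_r=\partial_X\Phi(r,\Gamma_r)$. This operator on $\EC$ is given by
\[\DC_r(X)=V_r(1\otimes X)V_r^{\mathsf T},\qquad\text{where }V_r=r\,\bar G^A_r|_{I\times Q}\,J.\]
We have $0<V_r(a,(y,b))\leq\bar G_R(a,yb)$ for all $a,b\in I$ and $y\in Y$. Each entry of $\DC_r(X)$ is thus a combination of all the entries of $X$, with positive coefficients.

\begin{Lemma}\label{lemPerron}
The operator $\DC_r$ is compact. Its spectral radius $\varrho_r$ is an algebraically simple eigenvalue, with an eigenvector $X_r\geq0$. There is a continuous linear form $\phi_r$ on $\EC$ such that $\phi_r\circ\DC_r=\varrho_r\phi_r$ and $\phi_r(X)>0$ for every nonzero $X\geq0$.
\end{Lemma}

\begin{proof}
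We omit the index $r$. Let $\pi_k$ be the projection of $\ell^2(I)$ onto the finite dimensional space $\ell^2(I\cap W_{\leq k})$. A point $a\in I$ is within $m$ of $A^c\subset yB$. By \eqref{eqSeparated} and \eqref{eqChoice}, we get $d(a,yb)\geq\ell(b)-C$ for $b\in I$, uniformly in $a$ and $y$. The points $a$ and $yb$ lie in the negligible set $QW_{\leq m}$. By Lemma~\ref{lemRadial}, $\|V(1\otimes(1-\pi_k))\|\to0$. Therefore $\DC$ is the limit in norm of the finite rank operators $X\mapsto\DC(\pi_kX\pi_k)$, and it is compact.

Let $E_{ab}$ be the elementary matrices. For all $a,b,a',b'$, we have $\DC(E_{a'b'})\geq cE_{ab}$ for some $c>0$. In particular $\varrho>0$. The real matrices of $\EC$ form a Banach lattice, on which $\DC$ is compact and positive. By the Krein-Rutman theorem \cite[Theorem 19.2]{De}, $\varrho$ is an eigenvalue of $\DC$ and of its transpose, with nonzero nonnegative eigenvectors $X_r$ and $\phi$.

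We have $\phi(X)=\lim_k\varrho^{-1}\phi(\DC(\pi_kX\pi_k))=\lim_k\phi(\pi_kX\pi_k)$. Thus $\phi(E_{ab})>0$ for some $(a,b)$. Then $\phi(E_{a'b'})=\varrho^{-1}\phi(\DC E_{a'b'})>0$ for all $(a',b')$, which is the asserted positivity.

Let $X\neq0$ be real, with $\DC X=\varrho X$. The matrix $\DC|X|-\varrho|X|$ is nonnegative and is annihilated by $\phi$, so it is zero. Hence $\DC|X|=|\DC X|$, which forces $X\geq0$ or $X\leq0$. Thus $\phi(X)\neq0$, and the eigenspace is a line. As $\phi$ vanishes on the image of $\DC-\varrho$, there is no Jordan block.
\end{proof}

\begin{Lemma}\label{lemCritical}
We have $\varrho_R=1$.
\end{Lemma}

\begin{proof}
For $r<R$, differentiating \eqref{eqFixed} gives $\Gamma'_r=\partial_z\Phi(r,\Gamma_r)+\DC_r\Gamma'_r$. The matrices $\Gamma'_r$ and $\partial_z\Phi(r,\Gamma_r)$ are nonnegative and nonzero. Applying $\phi_r$, we get $\varrho_r<1$. Now $\DC_r\to\DC_R$ in norm, and an isolated eigenvalue of $\DC_R$ is a limit of spectral values of $\DC_r$. Hence $\varrho_R\leq1$.

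Suppose that $\varrho_R<1$. Since $\Gamma_r\to\Gamma_R$, the implicit function theorem extends $r\mapsto\Gamma_r$ holomorphically to a neighbourhood of $R$. By \eqref{eqRoot}, the same is true of $G_r(e)$. This contradicts Pringsheim's theorem.
\end{proof}

\begin{Theorem}\label{thmBranch}
For every $w\in W$ and for $r\leq R$ close to $R$, the function $G_r(w)$ is a convergent power series in $\sqrt{R-r}$. The coefficient of $\sqrt{R-r}$ is negative.
\end{Theorem}

\begin{proof}
Write $\phi=\phi_R$ and normalize $\phi(X_R)=1$. By the two previous lemmas, $\EC=\C X_R\oplus\ker\phi$ and $1-\DC_R$ is invertible on $\ker\phi$. We solve $X=\Phi(z,X)$ near $(R,\Gamma_R)$ in the form
\[X=\Gamma_R+tX_R+X',\qquad X'\in\ker\phi.\]
The component of the equation in $\ker\phi$ determines $X'$ as a holomorphic function of $(z,t)$, with $X'=O(|z-R|+|t|^2)$. As $\phi\circ\DC_R=\phi$, the remaining scalar equation is
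\begin{equation}\label{eqReduced}
\alpha(z-R)+\beta t^2+O\big(|z-R|^2+|z-R||t|+|t|^3\big)=0.
\end{equation}
Here $\alpha=\phi(\partial_z\Phi(R,\Gamma_R))>0$. Moreover $\beta=\phi\big((\mathsf G\mathsf M\mathsf G\mathsf M\mathsf G)|_{I\times I}\big)$, where
\[\mathsf G=\bar G_R^A|_{Q\times Q}\qquad\text{and}\qquad\mathsf M=R^2J(1\otimes X_R)J^{\mathsf T}.\]
The entries of $\mathsf G$ are positive and $\mathsf M$ is nonnegative and nonzero, so $\beta>0$.

The solutions near $(R,\Gamma_R)$ therefore form one holomorphic curve, which is real for real $t$:
\[z=R-\frac\beta\alpha t^2+O(t^3),\qquad X=\Gamma_R+tX_R+O(t^2).\]
For $r<R$ close to $R$, the point $(r,\Gamma_r)$ lies on this curve, with $t=\phi(\Gamma_r-\Gamma_R)<0$. Hence $t=-\sqrt{\alpha/\beta}\,\sqrt{R-r}+\cdots$ is a convergent power series in $\sqrt{R-r}$. We conclude with \eqref{eqRoot} and \eqref{eqRootPositive}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmMain}}\label{subEnd}

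We now only assume that the walk is irreducible. Let $\nu_{x,y}$ be the real spectral measure of $P$ such that $p_n(x,y)=\int t^n\,d\nu_{x,y}(t)$. We claim that on some interval $[\rho-\varepsilon,\rho]$,
\begin{equation}\label{eqDensity}
d\nu_{x,y}(t)=h(t)\sqrt{\rho-t}\,dt,\qquad\text{with $h$ holomorphic near $\rho$ and }h(\rho)>0.
\end{equation}

Suppose first that $\mu(s)>0$ for all $s\in S$. By Theorem~\ref{thmBranch}, for real $\zeta>\rho$ close to $\rho$,
\begin{equation}\label{eqStieltjes}
\int\frac{d\nu_{x,y}(t)}{\zeta-t}=\zeta^{-1}G_{1/\zeta}(x,y)=h_0(\zeta)-\pi h(\zeta)\sqrt{\zeta-\rho},
\end{equation}
where $h_0$ and $h$ are holomorphic near $\rho$, real on the real axis, and $h(\rho)>0$. This identity extends to a disc around $\rho$ slit along $(-\infty,\rho]$. Stieltjes inversion then gives \eqref{eqDensity}.

In general, set $\psi(t)=((1+t)/2)^k$. For large $k$, the walk $\psi(P)$ satisfies the assumptions of subsection~\ref{subWalks}. Its spectral measures are the images of those of $P$ under $\psi$. The map $\psi$ is increasing on $[-1,1]$ and biholomorphic near $\rho$. So \eqref{eqDensity} for $\psi(P)$ implies \eqref{eqDensity} for $P$, which proves the claim.

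Conversely, \eqref{eqDensity} implies \eqref{eqStieltjes}. Indeed, the sum of the Stieltjes transform and of $\pi h(\zeta)\sqrt{\zeta-\rho}$ is bounded near $\rho$ and has no jump across the slit. This proves (1). The measure $\nu_{x,x}$ does not depend on $x$, and the vectors $\mathbf 1_x$ span a dense subspace of $\ell^2(\Delta)$. Hence \eqref{eqDensity} also proves (3).

It remains to prove (2). The substitution $t=\rho e^{-u}$ and Watson's lemma show that the contribution of $[\rho-\varepsilon,\rho]$ to $\int t^n\,d\nu_{x,y}$ has the required expansion, with a positive leading coefficient. As the walk is symmetric, its period is $1$ or $2$.

If the period is $1$, there is an odd $k$ such that $c=p_k(x,x)>0$, and $c$ does not depend on $x$. The kernel $P^k-c$ is symmetric and nonnegative. Its norm is therefore the maximum of its spectrum, which is $\rho^k-c$. It follows that $-\rho$ is not in the spectrum of $P$, and the rest of the integral is exponentially smaller than $\rho^n$.

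If the period is $2$, then $p_n(x,y)$ vanishes for all $n$ of one parity. The measure $\nu_{x,y}$ is then even or odd. For $n$ of the other parity, the intervals $[-\rho,-\rho+\varepsilon]$ and $[\rho-\varepsilon,\rho]$ give the same contribution, and the rest is again exponentially smaller than $\rho^n$. \qed

\subsection{Consequences}

\begin{Corollary}\label{corSurface}
The conclusions of Theorem~\ref{thmMain} hold for the simple random walk on the fundamental group of a closed orientable surface of genus $g\geq2$, with its standard generators.
\end{Corollary}

\begin{proof}
The Cayley graph is the $1$-skeleton of the tiling of the hyperbolic plane by regular $4g$-gons, with $4g$ of them around each vertex. This tiling is self-dual. The graph is thus also the Cayley graph of the Coxeter group generated by the reflections in the sides of a regular $4g$-gon with angles $\pi/2g$. We apply Theorem~\ref{thmMain} to the thin building of this type.
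\end{proof}

\begin{Corollary}\label{corAnalytic}
Let $S'\subset W$ be a finite symmetric set containing $S$. The spectral radius $\rho$ is a real analytic function of $\mu$, on the set of symmetric probability measures with support $S'$.
\end{Corollary}

\begin{proof}
The sets used in section~\ref{secEquation} can be chosen to depend only on $S'$. The maps $\Phi$ and $\Phi_e$ are then holomorphic in $(\mu,z,X)$. Fix $\mu_0$ and keep $\mu$ as a parameter in \eqref{eqReduced}. For $\mu$ near $\mu_0$, the solutions form a curve $z=Z(\mu,t)$. Since $\partial_t^2Z<0$, the function $Z(\mu,\cdot)$ has a unique critical point $t(\mu)$ near $0$, and $R^*(\mu)=Z(\mu,t(\mu))$ is analytic.

Fix $r_0<R(\mu_0)$ close to $R(\mu_0)$. The matrix $\Gamma_r$ is continuous in $(\mu,r)$ near $(\mu_0,r_0)$, so it lies on the branch $t<t(\mu)$. Along this branch, \eqref{eqRoot} continues $G_r(e)$ analytically to $[r_0,R^*(\mu))$. By \eqref{eqRootPositive} and continuity, the derivative of this continuation is unbounded near $R^*(\mu)$. Pringsheim's theorem gives $R(\mu)=R^*(\mu)$.
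\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} P. Abramenko and K. S. Brown. \emph{Buildings. Theory and applications}. Graduate Texts in Mathematics 248, Springer, 2008.
\bibitem{Bo} N. Bourbaki. \emph{Groupes et alg\`ebres de Lie, chapitres 4, 5 et 6}. Hermann, 1968.
\bibitem{DOP} F. Dal'bo, J.-P. Otal and M. Peign\'e. S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis. \emph{Israel J. Math.} 118, 2000.
\bibitem{Da} M. W. Davis. \emph{The geometry and topology of Coxeter groups}. Princeton University Press, 2008.
\bibitem{De} K. Deimling. \emph{Nonlinear functional analysis}. Springer, 1985.
\bibitem{DJ} A. Dranishnikov and T. Januszkiewicz. Every Coxeter group acts amenably on a compact space. \emph{Topology Proc.} 24, 1999.
\bibitem{DG} M. Dussaule and I. Gekhtman. Stability phenomena for Martin boundaries of relatively hyperbolic groups. \emph{Probab. Theory Related Fields} 179, 2021.
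\bibitem{FS} P. Flajolet and R. Sedgewick. \emph{Analytic combinatorics}. Cambridge University Press, 2009.
\bibitem{GH} \'E. Ghys and P. de la Harpe, editors. \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}. Birkh\"auser, 1990.
\bibitem{GMP} L. A. Gilch, S. M\"uller and J. Parkinson. Limit theorems for random walks on Fuchsian buildings and Kac-Moody groups. arXiv:1411.7496.
\bibitem{Go} S. Gou\"ezel. Local limit theorem for symmetric random walks in Gromov-hyperbolic groups. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem{GL} S. Gou\"ezel and S. P. Lalley. Random walks on co-compact Fuchsian groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.
\bibitem{Gr} M. Gromov. Hyperbolic groups. In \emph{Essays in group theory}, Springer, 1987.
\bibitem{Ha} P. de la Harpe. Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint. \emph{C. R. Acad. Sci. Paris} 307, 1988.
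\bibitem{KS} I. Kapovich and H. Short. Greenberg's theorem for quasiconvex subgroups of word hyperbolic groups. \emph{Canad. J. Math.} 48, 1996.
\bibitem{La1} S. P. Lalley. Finite range random walk on free groups and homogeneous trees. \emph{Ann. Probab.} 21, 1993.
\bibitem{La2} S. P. Lalley. Random walks on infinite free products and infinite algebraic systems of generating functions. Preprint, 2002.
\bibitem{Pa1} J. Parkinson. Buildings and Hecke algebras. \emph{J. Algebra} 297, 2006.
\bibitem{Pa2} J. Parkinson. Isotropic random walks on affine buildings. \emph{Ann. Inst. Fourier} 57, 2007.
\bibitem{Pa3} J. Parkinson. Buildings, groups of Lie type, and random walks. arXiv:1803.10880.
\bibitem{PS} J. Parkinson and B. Schapira. A local limit theorem for random walks on the chambers of $\tilde A_2$ buildings. \emph{Progress in Probability} 64, Birkh\"auser, 2011.
\bibitem{Wo} W. Woess. \emph{Random walks on infinite graphs and groups}. Cambridge University Press, 2000.
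\end{thebibliography}

\end{document}
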